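\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sphere}{{\mathbb S}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\LapC}{\Delta_{\mathcal C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Moving planes and rigidity on cones]{Moving planes and rigidity results on cones over compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the symmetry theorems of Gidas, Ni and Nirenberg to the cone over any compact manifold of dimension $d\ge2$ with Ricci curvature at least $d-1$, whose boundary is empty or convex. The nonlinearity is an arbitrary Lipschitz function, and the manifold need not have any isometry. In particular, positive solutions of $-\Delta u=f(u)$ in a spherical sector, with mixed boundary conditions, are radial for every convex cone of $\R^n$, $n\ge3$. The proof replaces the difference between a solution and its mirror image by a maximum over pairs of points. We show that this maximum is a subsolution on a Euclidean half-space, where planes can be moved. The geometric assumption is optimal for cones over round spheres and for circular cones.
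\end{abstract}

\maketitle
\thispagestyle{empty}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}\label{Sec:Intro}

There are two classical ways of proving that a positive solution of a semilinear elliptic equation does not depend on some of the variables. The first uses integral identities derived from Bochner's formula, and goes back to M.~Obata~\cite{Obata} and to B.~Gidas and J.~Spruck~\cite{GS}. It needs no symmetry of the underlying space, only a lower bound on the Ricci curvature, but it is tied to nonlinearities that behave like a power. The second is the method of moving planes of A.D.~Alexandrov~\cite{Alexandrov}, J.~Serrin~\cite{Serrin}, and B.~Gidas, W.-M.~Ni and L.~Nirenberg~\cite{GNN1,GNN2}. It applies to any Lipschitz nonlinearity, but it needs a continuous family of reflections. The purpose of this paper is to make the second method work under the geometric assumption of the first.

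A model result of the first kind is due to M.-F.~Bidaut-V\'eron and L.~V\'eron~\cite{BVV}. On a closed manifold $(M,g)$ of dimension $d$ with $\Ric\ge(d-1)\,g$, the positive solutions of
\begin{equation}\label{Eqn:Compact}
-\,\Delta_gv+\frac\Lambda{p-2}\,\big(v-v^{p-1}\big)=0
\end{equation}
are constant if $p>2$ is subcritical and $0<\Lambda\le d$. J.~Dolbeault, M.J.~Esteban and M.~Loss~\cite{DEL14} interpreted this \emph{rigidity} by means of a nonlinear flow, refined the range of $\Lambda$, and replaced $v^{p-1}$ by functions $f$ such that $v\,f'(v)\le(p-1)\,f(v)$. Equation~\eqref{Eqn:Compact} arises by separation of variables on the cone over $M$. On the cone, rigidity means that a solution is constant along $M$. For the weighted critical equation, this is the symmetry theorem of~\cite{DEL16}. Here we establish rigidity on the cone without any structural condition on the nonlinearity.

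Throughout the paper, $(M,g)$ is a smooth compact connected Riemannian manifold of dimension $d\ge2$, possibly with boundary, and $n:=d+1$. We denote by $\nu$ the outer unit normal to $\partial M$, and by $\lambda_1$ the first positive eigenvalue of $-\Delta_g$, with Neumann conditions if $\partial M\neq\emptyset$. Our geometric assumption is
\begin{equation}\label{H}\tag{H}
\Ric\ge(d-1)\,g\,,\quad\mbox{and $\partial M$ is empty or convex.}
\end{equation}
Here convex means that the second fundamental form is non-negative. The cone $\C=(0,\infty)\times M$ has the metric $dr^2+r^2g$ and the Laplacian
\[
\LapC=\partial_r^2+\frac dr\,\partial_r+\frac1{r^2}\,\Delta_g\,.
\]
Under \eqref{H}, its Ricci curvature is non-negative. Given $R\in(0,\infty]$, we consider
\begin{equation}\label{Eqn}
-\,\LapC u=f(r,u)\quad\mbox{in}\quad(0,R)\times M\,,\qquad\partial_\nu u=0\quad\mbox{on}\quad(0,R)\times\partial M\,.
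\end{equation}
The function $f(r,s)$ is defined for finite $r\in(0,R]$ and for $s\ge0$. We assume that
\begin{equation}\label{F}\tag{F}
\mbox{$f$ is continuous, non-increasing in $r$, and Lipschitz in $s$ on compact sets.}
\end{equation}
A \emph{positive solution} is a function $u\in C^2((0,R)\times M)$ which solves \eqref{Eqn} and is positive on $(0,R)\times M$. Nothing is required at the vertex $r=0$, where $u$ may be singular.

\begin{thm}\label{Thm:Ball}
Assume \eqref{H}, \eqref{F} and $R<\infty$. Let $u$ be a positive solution of \eqref{Eqn} which extends continuously by $0$ to $\{R\}\times M$. Then $u$ depends only on $r$ and is strictly decreasing.
\end{thm}

For $M=\Sphere^d$, this is the theorem of~\cite{GNN1}, in a version for the punctured ball. On the whole cone we need a condition at infinity, as in the Euclidean case. We assume that there is a continuous function $k\ge0$ with $\int_1^\infty r\,k(r)\,dr<\infty$ such that, for all large $r$,
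\begin{equation}\label{Infinity}
f(r,s)-f(r,t)\le k(r)\,(s-t)\quad\mbox{if}\quad0\le t<s\le\max_Mu(r,\cdot)\,.
\end{equation}
For solutions tending to $0$, this holds with $k=0$ if $f=f(s)$ is non-increasing near $s=0$. It also holds if $f=s^q$ with $q>1$ and $u=O(r^{-a})$ with $a\,(q-1)>2$.

\begin{thm}\label{Thm:Entire}
Assume \eqref{H}, \eqref{F}, $R=\infty$ and $\diam M<\pi$. Let $u$ be a positive solution of \eqref{Eqn} which tends uniformly to $0$ as $r\to\infty$ and satisfies \eqref{Infinity}. Then $u$ depends only on $r$ and is strictly decreasing.
\end{thm}

Among closed manifolds, the condition on the diameter excludes only the unit sphere, by Cheng's theorem~\cite{Cheng}. In that case $\C=\R^n\setminus\{0\}$ and solutions can be translated.

The results apply in particular when $M$ is a smooth convex domain of $\Sphere^d$, and the smoothness can be removed. Let $\Sigma\subset\R^n$ be an open convex cone with vertex $0$, and let $f$ be locally Lipschitz on $[0,\infty)$. We call $u$ a \emph{positive Neumann solution in $\Sigma\cap B_R$} if $u$ is continuous and positive on $\overline\Sigma\cap B_R$, belongs to $H^1(\Sigma\cap B_\rho)$ for every $\rho<R$, and
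\[
\int_\Sigma\nabla u\cdot\nabla\varphi\,dx=\int_\Sigma f(u)\,\varphi\,dx\quad\forall\,\varphi\in C_c^\infty(B_R)\,.
\]

\begin{thm}\label{Thm:Convex}
Let $n\ge3$, let $\Sigma\subset\R^n$ be any open convex cone, and let $u$ be a positive Neumann solution in $\Sigma\cap B_R$ such that $u(x)\to0$ uniformly as $|x|\to R$. Assume
\begin{enumerate}
\item[(i)] either that $R<\infty$,
\item[(ii)] or that $R=\infty$, $\overline\Sigma$ contains no line, and $f$ is non-increasing near $0$.
\end{enumerate}
Then $u$ is a strictly decreasing function of $|x|$.
\end{thm}

In 1989, H.~Berestycki and F.~Pacella~\cite{BP} proved symmetry in sectors bounded by two hyperplanes meeting at an angle at most $\pi$. This settles the question for convex cones in the plane. To our knowledge, the case of a general convex cone in dimension $n\ge3$ with a general nonlinearity has remained open since then. The obstacle is that a reflection does not preserve the cone, so that the Neumann condition gives no information on the reflected solution.

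Some geometric assumption is needed, and \eqref{H} cannot be relaxed within the two simplest families of examples.

\begin{prop}\label{Prop:Optimal}
Let $M$ be such that $\lambda_1<d$. Then there are $R<\infty$ and an affine function $f=f(s)$ for which \eqref{Eqn} has a bounded positive solution which vanishes at $r=R$ and is not constant along $M$. Consequently, if $M$ is a round sphere of any radius, or a geodesic ball of $\Sphere^d$ of radius less than $\pi$, the conclusion of Theorem~\ref{Thm:Ball} holds for all $R$ and $f$ if and only if \eqref{H} holds.
\end{prop}

\medskip Let us describe the method. For $0<\lambda<R$ and $X\in\R^n$, let $X^\lambda:=(2\lambda-X_1,X_2,\dots,X_n)$ be the mirror image of $X$ in the hyperplane $\{X_1=\lambda\}$. Let $Z$ be the $X_1$-axis, and
\[
D_\lambda:=\big\{X\in\R^n\setminus Z\,:\,X_1>\lambda\,,\ |X|<R\big\}\,.
\]
If $X\in D_\lambda$, then $0<|X^\lambda|<|X|$, and the angle $\theta_\lambda(X)$ between $X$ and $X^\lambda$ belongs to $(0,\pi)$. A pair of points $x=(r,\omega)$, $y=(r',\omega')$ of $\C$ is said to be \emph{admissible at $X$} if
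\[
r=|X|\,,\quad r'=|X^\lambda|\,,\quad\dist(\omega,\omega')\le\theta_\lambda(X)\,.
\]
To a function $u$ on the cone, we associate the function on $D_\lambda$ given by
\begin{equation}\label{Def:V}
V_\lambda(X):=\max\big\{u(x)-u(y)\,:\,(x,y)\mbox{ is admissible at }X\big\}\,.
\end{equation}
A pair achieving the maximum is called \emph{optimal}. When $M=\Sphere^d$, the function $V_\lambda$ records the worst violation of the reflection inequality, at given radii, over all hyperplanes at distance at least $\lambda$ from the origin. The definition itself involves only distances. The following comparison theorem is the core of the paper. In it, $\Delta$ is the Laplacian of $\R^n$.

\begin{thm}\label{Thm:Comparison}
Assume \eqref{H}, and let $u\in C^2((0,R)\times M)$ satisfy $\partial_\nu u=0$ on $(0,R)\times\partial M$. If $\varphi$ is of class $C^2$ and $V_\lambda-\varphi$ has a local maximum at $X_0\in D_\lambda$, then there is an optimal pair $(x_0,y_0)$ at $X_0$ such that
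\begin{equation}\label{Ineq:Comparison}
\Delta\varphi(X_0)\ge\LapC u(x_0)-\LapC u(y_0)\,.
\end{equation}
\end{thm}

Thus $V_\lambda$ satisfies, in the viscosity sense, the differential inequality that $u(X)-u(X^\lambda)$ satisfies in Euclidean space. The planes are then moved in $\R^n$, and the geometry of $M$ plays no further role.

Section~\ref{Sec:Preliminary} contains a second variation computation and two auxiliary lemmas. Theorem~\ref{Thm:Comparison} is proved in Section~\ref{Sec:Comparison}, and Theorems~\ref{Thm:Ball} and~\ref{Thm:Entire} in Section~\ref{Sec:Proofs}. Section~\ref{Sec:Consequences} deals with non-smooth convex cones, uniqueness, cooperative systems and optimality. Open questions are collected in Section~\ref{Sec:Conclusion}.

\medskip We end this introduction with the earlier work that is closest to ours. In convex cones, minimizers can be treated by symmetrization, following P.-L.~Lions, F.~Pacella and M.~Tricarico~\cite{LPT}. For arbitrary solutions, S.~Dipierro, G.~Poggesi and E.~Valdinoci~\cite{DPV} combine the isoperimetric inequality with Pohozaev's identity, after an idea of Lions~\cite{Lions}. This requires a sign condition on $f$ and, for the Laplacian in dimension $n\ge3$, a structural condition as well. Integral identities have been used for the critical power by G.~Ciraolo, A.~Figalli and A.~Roncoroni~\cite{CFR}, recently on manifolds with convex boundary by J.~Li~\cite{Li}, and for the overdetermined torsion problem by F.~Pacella and G.~Tralli~\cite{PT}. The role of the condition $\lambda_1<n-1$ in symmetry breaking was brought out by G.~Ciraolo, F.~Pacella and C.~Polvara~\cite{CPP}, and Proposition~\ref{Prop:Optimal} is an explicit example in that spirit. For Caffarelli-Kohn-Nirenberg inequalities, see \cite{DEL16} and the recent paper~\cite{FLZ}.

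Moving planes on manifolds have been used in the presence of isometric reflections, as in~\cite{ADG}. We follow the version of the method due to H.~Berestycki and L.~Nirenberg~\cite{BN}; see \cite{LiNi} for entire solutions and \cite{Terracini} for singular ones. The idea of comparing two points by means of the second variation of length comes from the coupling by reflection of W.S.~Kendall~\cite{Kendall} and M.~Cranston~\cite{Cranston}, and from the two-point maximum principles of B.~Andrews and J.~Clutterbuck~\cite{AC}. Gradient comparison for semilinear equations under Ricci bounds is studied in \cite{AX,EGM,Sun}. These works compare a solution with a one-dimensional profile. The new ingredient here is the function \eqref{Def:V}, which compares a solution with itself at two different radii.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary computations}\label{Sec:Preliminary}

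Under \eqref{H}, any two points of $M$ are joined by a minimizing curve which is a geodesic, and this geodesic can be taken in the interior of $M$ if its endpoints are interior points. See \cite{BGS} for the case $\partial M\neq\emptyset$.

A pair of points at distance at most $\theta+\eps$ lies within $\eps$ of a pair at distance at most $\theta$. Hence, for any continuous function $u$,
\begin{equation}\label{Def:m}
m(r,r',\theta):=\max\big\{u(r,\omega)-u(r',\omega')\,:\,\dist(\omega,\omega')\le\theta\big\}
\end{equation}
is continuous, and $m(r,r,0)=0$. In particular, $V_\lambda(X)=m\big(|X|,|X^\lambda|,\theta_\lambda(X)\big)$ is continuous in $(\lambda,X)$.

The first lemma extends an admissible pair to a family of admissible pairs which behaves, to second order, like a point and its mirror image. It is the only place where the Ricci curvature enters. If $e$ is a tangent vector to $M$, we write $\partial_ew$ for the derivative of $w$ along $e$ at fixed $r$.

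\begin{lem}\label{Lem:Lift}
Assume \eqref{H}. Let $x_0=(r_0,\omega_0)$, $y_0=(r_0',\omega_0')$ be admissible at $X_0\in D_\lambda$, with $\omega_0$ and $\omega_0'$ in the interior of $M$. Set $\ell:=\dist(\omega_0,\omega_0')$ and let $\eta>0$. There are smooth maps $x$ and $y$ from a neighborhood of $X_0$ to $\C$ such that $x(X_0)=x_0$, $y(X_0)=y_0$, the pair $(x(X),y(X))$ is admissible at $X$, and for every function $w$ of class $C^2$,
\begin{equation}\label{Eqn:Lift}
\Delta(w\circ x)(X_0)=\LapC w(x_0)\,,\qquad\Delta(w\circ y)(X_0)=\LapC w(y_0)+\sigma\,\partial_ew(y_0)\,.
\end{equation}
If $\ell<\theta_\lambda(X_0)$, the last term is absent. If $\ell=\theta_\lambda(X_0)$, then $\sigma\ge-\,\eta$ and $e=\gamma'(\ell)$, where $\gamma:[0,\ell]\to M$ is a minimizing unit speed geodesic from $\omega_0$ to $\omega_0'$.
\end{lem}

\begin{proof}
Let $\Pi\subset\R^n$ be the plane spanned by $X_0$ and $X_0^\lambda$. It contains the axis $Z$. Let $\bar\gamma$ be the minimizing arc of $\Sphere^d$ from $X_0/r_0$ to $X_0^\lambda/r_0'$. Along $\bar\gamma$ we use the parallel frame $\bar e_1=\bar\gamma',\bar e_2,\dots,\bar e_d$, where $\bar e_2,\dots,\bar e_d$ is a fixed orthonormal basis of $\Pi^\perp$. Let $a(X)$ and $a'(X)\in\R^d$ be the normal coordinates of $X/|X|$ and $X^\lambda/|X^\lambda|$, centered at the two endpoints of $\bar\gamma$, with respect to this frame.

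Given orthonormal bases $(e_i)$ at $\omega_0$ and $(e_i')$ at $\omega_0'$, set
\[
x(X):=\Big(|X|,\exp_{\omega_0}\!\big(\textstyle\sum_ia_i\,e_i\big)\Big)\,,\qquad\tilde y(X):=\Big(|X^\lambda|,\exp_{\omega_0'}\!\big(\textstyle\sum_ia_i'\,e_i'\big)\Big)\,.
\]
At the center of normal coordinates, the Laplace-Beltrami operator is the sum of the second derivatives, both on $\Sphere^d$ and on $M$. Writing $\Delta$ in polar coordinates, and using that $X\mapsto X^\lambda$ is an isometry of $\R^n$, we get
\begin{equation}\label{Eqn:Normal}
\Delta(w\circ x)(X_0)=\LapC w(x_0)\,,\qquad\Delta(w\circ\tilde y)(X_0)=\LapC w(y_0)\,.
\end{equation}
If $\ell<\theta_\lambda(X_0)$, the pair $(x,\tilde y)$ is admissible near $X_0$ by continuity, and we take $y=\tilde y$.

Assume now that $\ell=\theta_\lambda(X_0)\in(0,\pi)$. Take $\gamma$ in the interior of $M$, and choose as bases the values at $s=0$ and $s=\ell$ of a parallel orthonormal frame $e_1(s)=\gamma'(s),e_2(s),\dots,e_d(s)$. For small $a$, $a'\in\R^d$, define
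\[
J_1(s):=a_1+\frac s\ell\,(a_1'-a_1)\,,\qquad J_i(s):=\frac{a_i\sin(\ell-s)+a_i'\sin s}{\sin\ell}\quad\mbox{for }i\ge2\,.
\]
Let $L(a,a')$ be the length of the curve $s\mapsto\exp_{\gamma(s)}\big(\sum_iJ_i(s)\,e_i(s)\big)$. For $i$, $k\ge2$, let $K_{ik}(s):=\langle\operatorname{Rm}(e_i,\gamma')\,\gamma',e_k\rangle$, so that the trace of $K$ is $\Ric(\gamma',\gamma')$. The first and second variation formulas give
\[
L(a,a')=\ell+a_1'-a_1+\frac12\int_0^\ell\Big(\sum_{i\ge2}(J_i')^2-\sum_{i,k\ge2}K_{ik}\,J_i\,J_k\Big)\,ds+O\big(|a|^3+|a'|^3\big)\,.
\]
On the unit sphere, the $J_i$ are the components of a Jacobi field along $\bar\gamma$. The distance between the points with coordinates $a$ and $a'$ therefore has the same expansion, with $K_{ik}$ replaced by $\delta_{ik}$. For $a=a(X)$ and $a'=a'(X)$, this distance is $\theta_\lambda(X)$.

Set $\xi_i:=X\cdot\bar e_i$ for $i\ge2$. Since $\Pi$ contains $Z$, we also have $\xi_i=X^\lambda\cdot\bar e_i$. Up to errors of order $|X-X_0|^2$, we thus have $a_i=\xi_i/r_0$ and $a_i'=\xi_i/r_0'$, and hence
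\[
J_i(s)=h(s)\,\xi_i\,,\qquad h(s):=\frac1{\sin\ell}\left(\frac{\sin(\ell-s)}{r_0}+\frac{\sin s}{r_0'}\right).
\]
It follows that
\[
L\big(a(X),a'(X)\big)=\theta_\lambda(X)+q(X)+O\big(|X-X_0|^3\big)\,,
\]
where
\[
q(X):=-\,\frac12\int_0^\ell h^2\sum_{i,k\ge2}(K_{ik}-\delta_{ik})\,\xi_i\,\xi_k\,ds\,.
\]
The quadratic polynomial $q$ vanishes to second order at $X_0$, and by \eqref{H},
\[
\Delta q=-\int_0^\ell h^2\,\big(\Ric(\gamma',\gamma')-(d-1)\big)\,ds\le0\,.
\]
The function $q$ itself may have either sign, so we correct $\tilde y$ by sliding it along $\gamma$. Let $Q:=q+\frac\eta{2n}\,|X-X_0|^2$, and define $y$ as $\tilde y$, with $a_1'$ replaced by $a_1'-Q$. The length of the corresponding curve is
\[
\theta_\lambda(X)-\frac\eta{2n}\,|X-X_0|^2+O\big(|X-X_0|^3\big)\,,
\]
which is at most $\theta_\lambda(X)$ near $X_0$. So $(x,y)$ is admissible. Since $Q$ and $\nabla Q$ vanish at $X_0$, \eqref{Eqn:Lift} follows from \eqref{Eqn:Normal}, with $\sigma=-\,\Delta Q=-\,\Delta q-\eta\ge-\,\eta$.
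\end{proof}

The second lemma keeps optimal pairs away from the lateral boundary.

\begin{lem}\label{Lem:Boundary}
Assume \eqref{H}. Let $w_1$, $w_2\in C^1(M)$ be such that $\partial_\nu w_1<0<\partial_\nu w_2$ on $\partial M$, and let $\theta>0$. If $(\omega,\omega')$ maximizes $w_1(\omega)-w_2(\omega')$ under the constraint $\dist(\omega,\omega')\le\theta$, then $\omega$ and $\omega'$ are interior points.
\end{lem}

\begin{proof}
Suppose that $\omega\in\partial M$. Let $Y$ be the gradient of the distance to $\partial M$, multiplied by a non-negative cut-off function which equals $1$ at $\omega$ and is supported near $\omega$. Its flow $\Phi_t$ maps $M$ into itself for $t\ge0$. The point $\omega_t:=\Phi_t(\omega)$ satisfies $w_1(\omega_t)\ge w_1(\omega)+c\,t$ for some $c>0$ and all small $t>0$.

We claim that $\dist(\omega_t,\omega')\le\theta+o(t)$. This is clear if $\omega'=\omega$. Otherwise we may assume that $Y$ vanishes near $\omega'$. Let $\gamma$ be a minimizing unit speed geodesic from $\omega$ to $\omega'$. The derivative at $t=0$ of the length of $\Phi_t\circ\gamma$ is $\langle\nu,\gamma'(0)\rangle\le0$, which proves the claim.

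The constraint can thus be restored by moving $\omega'$ towards $\omega_t$ by a distance $o(t)$. This changes $w_2$ by $o(t)$ and contradicts maximality. The case $\omega'\in\partial M$ is symmetric.
\end{proof}

The third lemma is a standard form of the maximum principle in small domains, which we state so as to allow for the exceptional line $Z$. Let $N(X):=|X|^{2-n}/\big((n-2)\,|\Sphere^{n-1}|\big)$ be the Newtonian kernel, and recall that $n\ge3$.

\begin{lem}\label{Lem:Small}
Let $D\subset\R^n$ be open, and let $W$ and $c$ be non-negative continuous functions on $D$. Assume that $W$ is bounded, that it tends to $0$ at every point of $\partial D\setminus Z$ and at infinity, and that $\Delta W\ge-\,c\,W$ in the viscosity sense. If
\[
\kappa:=\sup_{X\in\R^n}\int_{\{W>0\}}N(X-Y)\,c(Y)\,dY<1\,,
\]
then $W\equiv0$.
\end{lem}

\begin{proof}
The inequality $\Delta W\ge-\,c\,W$ also holds in the sense of distributions~\cite{Ishii}. The potential $G:=N*(c\,W\,\mathbf1_D)$ is continuous in $D$ and satisfies $0\le G\le\kappa\,\sup W$. The function $W-G$ is subharmonic and bounded in $D$. Its upper limit is non-positive on $\partial D\setminus Z$ and at infinity. A line has codimension at least two, so $Z$ is a polar set. The extended maximum principle \cite[Chapter~5]{AG} then gives $W\le G$. Hence $\sup W\le\kappa\,\sup W$.
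\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A comparison with Euclidean space}\label{Sec:Comparison}

It is convenient to allow two different functions in \eqref{Def:V}.

\begin{lem}\label{Lem:Interior}
Assume \eqref{H}, and let $u_1$, $u_2\in C^2((0,R)\times M)$. Let $V(X)$ be the maximum of $u_1(x)-u_2(y)$ over the pairs admissible at $X$. Assume that $V-\varphi$ has a local maximum at $X_0\in D_\lambda$ for some $\varphi$ of class $C^2$, and that $V(X_0)$ is achieved by a pair $(x_0,y_0)$ of interior points. Then
\[
\Delta\varphi(X_0)\ge\LapC u_1(x_0)-\LapC u_2(y_0)\,.
\]
\end{lem}

\begin{proof}
Let $x$ and $y$ be given by Lemma~\ref{Lem:Lift}. The function $u_1\circ x-u_2\circ y$ is at most $V$ near $X_0$, with equality at $X_0$. So $u_1\circ x-u_2\circ y-\varphi$ has a local maximum at $X_0$, and by \eqref{Eqn:Lift},
\[
\Delta\varphi(X_0)\ge\LapC u_1(x_0)-\LapC u_2(y_0)-\sigma\,\partial_eu_2(y_0)\,.
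\]
If $\ell<\theta_\lambda(X_0)$, the last term is absent and we are done. Otherwise, replacing $\omega_0'=\gamma(\ell)$ by $\gamma(\ell-t)$ preserves admissibility, so optimality implies that $\partial_eu_2(y_0)\le0$. Since $\sigma\ge-\,\eta$, we have
\[
-\,\sigma\,\partial_eu_2(y_0)\ge-\,\eta\,|\partial_eu_2(y_0)|\,,
\]
and we conclude by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Comparison}]
If $\partial M=\emptyset$, apply Lemma~\ref{Lem:Interior} with $u_1=u_2=u$. Otherwise, fix $b\in C^\infty(M)$ with $\partial_\nu b=1$ on $\partial M$. For $\delta>0$, let $V^\delta$ be the function of Lemma~\ref{Lem:Interior} associated with $u_1=u-\delta\,b$ and $u_2=u+\delta\,b$. Then $V^\delta\to V_\lambda$ uniformly as $\delta\to0$.

Adding $|X-X_0|^4$ to $\varphi$, we may assume that the local maximum at $X_0$ is strict. Then $V^\delta-\varphi$ has a local maximum at a point $X_\delta$ which tends to $X_0$. Let $(x_\delta,y_\delta)$ achieve $V^\delta(X_\delta)$. By Lemma~\ref{Lem:Boundary}, these are interior points, and Lemma~\ref{Lem:Interior} yields
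\[
\Delta\varphi(X_\delta)\ge\LapC u(x_\delta)-\LapC u(y_\delta)-O(\delta)\,.
\]
Along a subsequence, $(x_\delta,y_\delta)$ converges to a pair which is admissible at $X_0$. This pair is optimal because $V^\delta(X_\delta)\to V_\lambda(X_0)$. Passing to the limit gives \eqref{Ineq:Comparison}.
\end{proof}

Suppose now that $u$ solves \eqref{Eqn}. Since $|X_0^\lambda|<|X_0|$ and $f$ is non-increasing in $r$, Inequality~\eqref{Ineq:Comparison} implies that
\begin{equation}\label{Ineq:Key}
\Delta\varphi(X_0)\ge f\big(|X_0|,u(y_0)\big)-f\big(|X_0|,u(x_0)\big)\,,\quad\mbox{where}\quad u(x_0)-u(y_0)=V_\lambda(X_0)\,.
\end{equation}
This inequality and the continuity of the function \eqref{Def:m} are all that we shall use from now on.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs}\label{Sec:Proofs}

In this section $u$ satisfies the assumptions of Theorem~\ref{Thm:Ball} or those of Theorem~\ref{Thm:Entire}. We begin with a strong maximum principle, which is where the boundary condition at $r=R$, or the condition on the diameter, is decisive.

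\begin{prop}\label{Prop:Strict}
If $\lambda\in(0,R)$ and $V_\lambda\le0$ in $D_\lambda$, then $V_\lambda<0$ in $D_\lambda$.
\end{prop}

\begin{proof}
When $X$ ranges over a compact subset of $D_\lambda$, admissible pairs stay in a compact subset of $(0,R)\times M$. By \eqref{Ineq:Key} and \eqref{F}, we therefore have $\Delta V_\lambda\ge C\,V_\lambda$ in the viscosity sense, locally in $D_\lambda$, for some constant $C\ge0$. The set $D_\lambda$ is connected because $n\ge3$. By the strong maximum principle, either $V_\lambda<0$ or $V_\lambda\equiv0$. It remains to exclude the second case.

If $R<\infty$, take $X\notin Z$ with $|X|=R$ and $X_1>\lambda$. Then $0<|X^\lambda|<R$, and $V_\lambda$ extends continuously to $X$ with the value $-\min_Mu(|X^\lambda|,\cdot)<0$. So $V_\lambda\not\equiv0$.

If $R=\infty$, set $U^+(r):=\max_Mu(r,\cdot)$ and $U^-(r):=\min_Mu(r,\cdot)$. Let $r_0>2\lambda$. If $X\notin Z$ has norm $r_0$ and is close to $(r_0,0,\dots,0)$, then $X^\lambda$ points in almost the opposite direction, so that $\theta_\lambda(X)>\diam M$. Near such a point, the constraint on the distance is void and
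\[
V_\lambda(X)=U^+(|X|)-U^-(|X^\lambda|)\,.
\]
Outside $Z$, the functions $|X|$ and $|X^\lambda|$ have linearly independent gradients, so the first can be varied while the second is kept fixed. If $V_\lambda\equiv0$, it follows that $U^+$ is constant near $r_0$. Hence $U^+$ is constant on $(2\lambda,\infty)$. This is impossible, since $U^+$ is positive and tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:Ball} and~\ref{Thm:Entire}]
Fix $\lambda_*\in(0,R)$. The solution $u$ is bounded on $\{r\ge\lambda_*\}$. By \eqref{F}, and by \eqref{Infinity} if $R=\infty$, there is a continuous function $c\ge0$ on $[\lambda_*,R)$ such that $\int_{\lambda_*}^Rr\,c(r)\,dr<\infty$ and
\begin{equation}\label{Ineq:c}
f(r,s)-f(r,t)\le c(r)\,(s-t)\quad\mbox{if}\quad r\ge\lambda_*\,,\quad0\le t<s\le\max_Mu(r,\cdot)\,.
\end{equation}

\noindent\emph{Step 1: a criterion for $V_\lambda\le0$.} Let $\lambda\in[\lambda_*,R)$ and $W:=\max(V_\lambda,0)$. Since $u$ is positive, $W(X)\le\max_Mu(|X|,\cdot)$. So $W$ is bounded and tends to $0$ as $|X|\to R$. It also tends to $0$ on $\{X_1=\lambda\}$, because $m(r,r,0)=0$. We claim that
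\[
\Delta W\ge-\,c(|X|)\,W\quad\mbox{in }D_\lambda
\]
in the viscosity sense. At a point where $W=0$, a test function touching $W$ from above has a local minimum, so there is nothing to prove. At a point where $W>0$, we have $0<u(y_0)<u(x_0)$ in \eqref{Ineq:Key}, and \eqref{Ineq:c} applies. Note that the behavior of $u$ at the vertex is not involved.

By Newton's theorem, for all $X\in\R^n$ and $\rho\in(\lambda_*,R)$,
\[
\int_{\rho<|Y|<R}N(X-Y)\,c(|Y|)\,dY\le\frac1{n-2}\int_\rho^Rr\,c(r)\,dr\,.
\]
Fix $\rho$ such that the right-hand side is at most $1/2$. As $c$ is bounded on $[\lambda_*,\rho]$, there is $\tau>0$ such that the integral of $N(X-Y)\,c(|Y|)$ over any subset of $\{\lambda_*\le|Y|\le\rho\}$ of measure at most $\tau$ is at most $1/4$, for all $X$. Lemma~\ref{Lem:Small} now shows that, for every $\lambda\in[\lambda_*,R)$,
\begin{equation}\label{Criterion}
\big|\{X\in D_\lambda\cap B_\rho\,:\,V_\lambda(X)>0\}\big|\le\tau\quad\Longrightarrow\quad V_\lambda\le0\mbox{ in }D_\lambda\,.
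\end{equation}

\noindent\emph{Step 2: moving the plane.} If $\lambda\ge\rho$, the set in \eqref{Criterion} is empty, so $V_\lambda\le0$. Define
\[
\lambda_0:=\inf\big\{\lambda\in[\lambda_*,R)\,:\,V_\mu\le0\mbox{ in }D_\mu\mbox{ for all }\mu\in[\lambda,R)\big\}\,.
\]
By continuity $V_{\lambda_0}\le0$, and by Proposition~\ref{Prop:Strict} the inequality is strict. Suppose that $\lambda_0>\lambda_*$. Choose a compact set $E\subset D_{\lambda_0}\cap B_\rho$ whose complement in $D_{\lambda_0}\cap B_\rho$ has measure at most $\tau/2$. For $\lambda<\lambda_0$ close to $\lambda_0$, we have $V_\lambda<0$ on $E$ and $|(D_\lambda\cap B_\rho)\setminus E|\le\tau$. By \eqref{Criterion}, $V_\lambda\le0$, which contradicts the definition of $\lambda_0$. Hence $\lambda_0=\lambda_*$. As $\lambda_*$ is arbitrary, we have proved that
\[
V_\lambda<0\quad\mbox{in }D_\lambda\,,\quad\forall\,\lambda\in(0,R)\,.
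\]

\noindent\emph{Step 3: conclusion.} Let $0<r'<r<R$, and let $\omega$, $\omega'\in M$ and $\theta$ be such that $\dist(\omega,\omega')<\theta<\pi$. Take two points $X$, $Y\in\R^n$ of norms $r$ and $r'$ which form the angle $\theta$. They are mirror images of each other in a hyperplane whose distance to the origin is
\[
\lambda=\frac{r^2-r'^2}{2\,|X-Y|}\in(0,R)\,.
\]
After a rotation, $X\in D_\lambda$ and $Y=X^\lambda$. The pair $\big((r,\omega),(r',\omega')\big)$ is admissible at $X$, and therefore
\[
u(r,\omega)<u(r',\omega')\,.
\]
Taking $\omega'=\omega$ shows that $u$ is strictly decreasing in $r$. Letting $r'\to r$ and exchanging $\omega$ and $\omega'$ shows that $u(r,\cdot)$ is locally constant, hence constant on $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Extensions and consequences}\label{Sec:Consequences}

We first remove the smoothness assumption in the case of convex cones. The nonlinear problem may be unstable under perturbations of the domain, so we approximate a linear problem instead. This is enough because Theorem~\ref{Thm:Comparison} applies to arbitrary functions.

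\begin{proof}[Proof of Theorem~\ref{Thm:Convex}]
If $\Sigma=\R^n$, we are in case (i) and Theorem~\ref{Thm:Ball} applies with $M=\Sphere^d$. Otherwise let $M:=\overline\Sigma\cap\Sphere^d$, endowed with the spherical distance. This is a compact geodesic space, so the function \eqref{Def:m} is continuous. In case (ii), we have $\diam M<\pi$, and \eqref{Infinity} holds with $k=0$. The arguments of Section~\ref{Sec:Proofs} therefore apply as soon as \eqref{Ineq:Key} is established.

There is a unit vector $e$ such that $\Sigma$ is the cone over an open convex subset $K$ of the hyperplane $\{x\cdot e=1\}$. Exhaust $K$ by an increasing sequence of smooth bounded convex open sets $K_j$, and let $\Sigma_j$ be the cone over $K_j$. The manifolds $M_j:=\overline\Sigma_j\cap\Sphere^d$ satisfy \eqref{H}, and their intrinsic distance is the spherical one.

Let $V_\lambda-\varphi$ have a local maximum at $X_0$, which we may assume to be strict, and fix $\rho\in(|X_0|,R)$. Let $u_j\in H^1(\Sigma_j\cap B_\rho)$ be the weak solution of
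\[
-\,\Delta u_j+u_j=f(u)+u\,,
\]
with $u_j=u$ on $\Sigma_j\cap\partial B_\rho$ and the homogeneous Neumann condition on $\partial\Sigma_j\cap B_\rho$. The functions $u_j$ are bounded in $H^1$ and in $L^\infty$, uniformly in $j$.

The convex cones $\Sigma_j$ and $\Sigma$ all contain $\Sigma_1$. They are therefore epigraphs, in a common direction, of functions with a common Lipschitz constant. Flatten the boundary and reflect evenly. The De Giorgi-Nash theorem then shows that $u$ and $u_j$ are H\"older continuous up to the lateral boundary in $B_{\rho'}$, for any $\rho'<\rho$, uniformly in $j$. Any limit of a subsequence of $(u_j)$ solves the same linear mixed problem in $\Sigma\cap B_\rho$, so it equals $u$. Hence
\[
\eps_j:=\sup_{\Sigma_j\cap B_{\rho'}}|u_j-u|\to0\,,
\]
where we fix $\rho'\in(|X_0|,\rho)$. By Schauder theory, $u_j\in C^2((0,\rho)\times M_j)$. Moreover $|\Delta u_j+f(u)|\le\eps_j$ in $\Sigma_j\cap B_{\rho'}$.

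Let $V^j$ be the function \eqref{Def:V} associated with $u_j$ and $M_j$. It differs by at most $2\,\eps_j$ from the function associated with $u$ and $M_j$. The latter increases pointwise to $V_\lambda$, because any pair of points of $M$ at distance at most $\theta>0$ is a limit of pairs of interior points at distance less than $\theta$. By Dini's theorem, $V^j\to V_\lambda$ uniformly near $X_0$. So $V^j-\varphi$ has a local maximum at a point $X_j\to X_0$. Theorem~\ref{Thm:Comparison} provides an optimal pair $(x_j,y_j)$ for $V^j$ at $X_j$ such that
\[
\Delta\varphi(X_j)\ge f\big(u(y_j)\big)-f\big(u(x_j)\big)-2\,\eps_j\,.
\]
A subsequence of these pairs converges to an optimal pair for $V_\lambda$ at $X_0$, and \eqref{Ineq:Key} follows.
\end{proof}

A radial Neumann solution in $\Sigma\cap B_R$ extends to a radial solution in $B_R$. Uniqueness questions in convex cones are thus reduced to the corresponding questions in the ball or in the whole space. For instance, the uniqueness results of \cite{GNN1} and of M.K.~Kwong~\cite{Kwong} give the following.

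\begin{cor}\label{Cor:Uniqueness}
Let $\Sigma\subset\R^n$ be an open convex cone, $n\ge3$, and let $1<q<\frac{n+2}{n-2}$.
\begin{enumerate}
\item[(i)] For $R<\infty$, the equation $-\,\Delta u=u^q$ has exactly one positive Neumann solution in $\Sigma\cap B_R$ which vanishes on $\{|x|=R\}$.
\item[(ii)] If $\overline\Sigma$ contains no line, the equation $-\,\Delta u+u=u^q$ has exactly one positive Neumann solution in $\Sigma$ which tends to $0$ at infinity. It is the restriction of the ground state of $\R^n$ centered at the vertex.
\end{enumerate}
\end{cor}

No variational structure has been used, and the method extends to cooperative systems, which were treated in the Euclidean ball by W.C.~Troy~\cite{Troy}.

\begin{thm}\label{Thm:Systems}
Assume \eqref{H} and $R<\infty$. For $i=1,\dots,I$, let $f_i(r,s)$ satisfy \eqref{F} with $s\in[0,\infty)^I$, and be non-decreasing in $s_j$ for every $j\neq i$. Let $u=(u_1,\dots,u_I)$ have positive components of class $C^2$ on $(0,R)\times M$, which extend continuously by $0$ to $r=R$ and solve
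\[
-\,\LapC u_i=f_i(r,u)\,,\qquad\partial_\nu u_i=0\,.
\]
Then every $u_i$ depends only on $r$ and is strictly decreasing.
\end{thm}

\begin{proof}
Let $V_\lambda^i$ be associated with $u_i$ by \eqref{Def:V}, and let $W:=\max(0,V_\lambda^1,\dots,V_\lambda^I)$. Suppose that $\varphi$ touches $W$ from above at a point $X_0$ where $W=V_\lambda^i>0$, and set $r:=|X_0|$. Theorem~\ref{Thm:Comparison} gives an optimal pair $(x_0,y_0)$ for $u_i$ such that
\begin{equation}\label{Ineq:System}
\Delta\varphi(X_0)\ge f_i\big(r,u(y_0)\big)-f_i\big(r,u(x_0)\big)\,.
\end{equation}
Let $s$ be the componentwise minimum of $u(x_0)$ and $u(y_0)$. Then $s_i=u_i(y_0)$, so that $f_i(r,u(y_0))\ge f_i(r,s)$. Since the pair is admissible, we have $0\le u_j(x_0)-s_j\le W(X_0)$ for all $j$. Hence $\Delta\varphi(X_0)\ge-\,C\,W(X_0)$, with $C$ independent of $\lambda\ge\lambda_*$. This gives \eqref{Criterion} for $\max_iV_\lambda^i$.

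If $V_\lambda^j\le0$ for all $j$, then $u_j(x_0)\le u_j(y_0)$ for all $j$ and all admissible pairs. Inequality~\eqref{Ineq:System} holds whenever $\varphi$ touches $V_\lambda^i$ from above, and it now shows that $\Delta V_\lambda^i\ge C\,V_\lambda^i$ locally. So $V_\lambda^i<0$ for each $i$, as in Proposition~\ref{Prop:Strict}. Steps 2 and 3 of Section~\ref{Sec:Proofs} are unchanged.
\end{proof}

We finally turn to optimality.

\begin{proof}[Proof of Proposition~\ref{Prop:Optimal}]
Let $\alpha:=(d-1)/2$ and $\beta:=\sqrt{\alpha^2+\lambda_1}$. Since $(\alpha+1)^2-\alpha^2=d$, we have $\alpha<\beta<\alpha+1$. Let $\mathrm J_\mu$ be the Bessel function of order $\mu$. Its first positive zero $z_\mu$ increases with $\mu$, see~\cite{Watson}. Take $R:=z_\beta\in(z_\alpha,z_{\alpha+1})$.

The function $\psi(r):=r^{-\alpha}\,\mathrm J_\alpha(r)$ solves $-\LapC\psi=\psi$, and $\psi'(r)=-\,r^{-\alpha}\,\mathrm J_{\alpha+1}(r)<0$ on $(0,R]$. Let $\chi$ be an eigenfunction of $-\Delta_g$ for $\lambda_1$. Then $\phi:=r^{-\alpha}\,\mathrm J_\beta(r)\,\chi(\omega)$ is bounded, solves $-\LapC\phi=\phi$, and vanishes at $r=R$. For small $\eps\neq0$, the function
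\[
u:=\psi(r)-\psi(R)+\eps\,\phi
\]
is positive for $r<R$, vanishes at $r=R$, and solves \eqref{Eqn} with $f(s)=s+\psi(R)$. It is not constant along $M$.

For the round sphere of radius $a$, we have $\lambda_1=d/a^2$, and \eqref{H} fails exactly when $a>1$. For a geodesic ball of $\Sphere^d$, \eqref{H} fails exactly when its radius belongs to $(\pi/2,\pi)$. In that case, let $\chi$ be the restriction of a non-zero linear function which vanishes at the center of the ball. It has mean zero, and
\[
\int_M\big(|\nabla\chi|^2-d\,\chi^2\big)=\int_{\partial M}\chi\,\partial_\nu\chi<0\,.
\]
So in both families, $\lambda_1<d$ whenever \eqref{H} fails.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}\label{Sec:Conclusion}

For rigidity on the cone to hold with every nonlinearity, \eqref{H} is sufficient and $\lambda_1\ge d$ is necessary. The gap between the two conditions is that of the Lichnerowicz inequality, and we do not close it. For Equation~\eqref{Eqn:Compact}, the integral criteria of~\cite{DEL14} narrow the analogous gap and allow the curvature to change sign. Lemma~\ref{Lem:Lift} uses the Ricci curvature only through its averages along minimizing geodesics, but these geodesics may be arbitrarily short. An integral criterion valid for all $f$ would thus require another idea.

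The same question arises for the weighted operator $\partial_r^2+\frac{\mathsf n-1}r\,\partial_r+\frac1{r^2}\,\Delta_g$ with $\mathsf n>d+1$. When $M$ is a round sphere and $f$ is the critical power, it is shown in~\cite{DEL16} that rigidity holds up to the threshold $\lambda_1=\mathsf n-1$. We do not know whether this remains true for every Lipschitz nonlinearity.

Finally, we have not treated Serrin's overdetermined problem in cones for a general $f$. It would require a version of Theorem~\ref{Thm:Comparison} at the free boundary, together with an analysis of the cases of equality in Lemma~\ref{Lem:Lift}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
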